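\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=15.2cm,textheight=23.7cm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist{nosep,leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\SL}{\mathrm{SL}_2}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

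\title[Harmonic fibrations of hyperbolic three-manifolds]
{Harmonic fibrations of closed hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed manifold has a nowhere vanishing harmonic one-form for some Riemannian
metric exactly when it fibers over the circle. We show that in dimension three
the metric can be hyperbolic: for every sufficiently large \(g\), there is a
closed hyperbolic three-manifold with a harmonic map to the circle which is a
fibration by surfaces of genus \(g\). There are also infinitely many examples of
bounded volume.

The proof starts on the figure-eight knot complement. We express its harmonic
one-form as an Eisenstein series of level two and deduce from the Fourier
expansion that it has no zeros. A minimum principle for the derivative along a
Killing field then shows that long Dehn fillings create no zeros. As a
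consequence, we obtain closed aspherical four-manifolds which carry conformally
flat almost-K\"ahler metrics and are not homotopy equivalent to any compact
complex surface.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fibrations, harmonic forms, and the hyperbolic metric}

Tischler's theorem \cite{Tischler} says that a closed manifold with a nowhere
vanishing closed one-form fibers over the circle. Conversely, by Calabi's
theorem \cite{Calabi}, every nowhere vanishing closed one-form on a closed
oriented manifold is harmonic for a suitable metric. So when the metric may be
chosen freely, the existence of a harmonic one-form without zeros is a
topological matter. Throughout, a \emph{harmonic} form is one that is closed and
coclosed.

A closed hyperbolic three-manifold \(M\) leaves no such freedom, since its
hyperbolic metric is unique. Each nonzero class in \(H^1(M;\Z)\) determines a
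harmonic map \(M\to\R/\Z\), unique up to rotation, whose differential is the
harmonic representative of the class. These maps have been used to compare the
Thurston norm with geometric norms by Brock and Dunfield \cite{BrockDunfield},
Stern \cite{Stern} and Han \cite{Han}. Fibered classes are abundant: by Agol's
theorem \cite{Agol}, every \(M\) has a finite cover which fibers. The question
is whether the harmonic map can ever \emph{be} a fibration, or whether the
hyperbolic metric always forces a critical point.

The known results on neighboring questions are negative. A nonzero harmonic
one-form on \(M\) never has constant length; see Han
\cite[Proposition 5.4]{Han} and Ceki\'c, Delarue, Dyatlov and Paternain
\cite[Proposition A.1]{CDDP}. Hass \cite{Hass} and Huang and Wang
\cite{HuangWang} found fibered hyperbolic manifolds with no fibration by
minimal surfaces. These results leave open the existence of a harmonic one-form
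without zeros, and we know of no earlier example. Our main theorem settles this
existence problem.

\begin{theorem}
\label{thm-main}
There are closed oriented hyperbolic three-manifolds which carry a nowhere
vanishing harmonic one-form. More precisely, the following hold.
\begin{enumerate}[label=(\roman*)]
\item For every sufficiently large integer \(g\), there are a closed oriented
hyperbolic three-manifold \(M_g\) and a harmonic map \(M_g\to\R/\Z\) which is a
fibration with connected fibers of genus \(g\). The manifolds \(M_g\) lie in
infinitely many commensurability classes.
\item There are infinitely many closed oriented hyperbolic three-manifolds of
uniformly bounded volume, each with a harmonic map to \(\R/\Z\) which is a
fibration.
\end{enumerate}
\end{theorem}

Thus, the obstruction to constant length does not extend to an obstruction to
nonvanishing. In particular, there is a harmonic function on hyperbolic
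three-space whose gradient has length bounded above and below by positive
constants.

\subsection{The cusped model}

All our examples come from one explicit form. We use the upper half-space
\(\HH=\{(z,t):z=x+iy\in\C,\ t>0\}\), and put \(\omega=e^{2\pi i/3}\) and
\(\OO=\Z[\omega]\). Riley \cite{Riley} identified the figure-eight knot
complement with \(N_8=\Gamma\backslash\HH\), where \(\Gamma\subset\PSL(\OO)\) is
generated by
\[
        A=\begin{pmatrix}1&1\\0&1\end{pmatrix},
        \qquad
        B=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix}.
\]

\begin{theorem}
\label{thm-cusped}
There is a harmonic function \(u:\HH\to\R\) such that \(\dd u\) is
\(\Gamma\)-invariant, \(u-x\) and all its derivatives decay exponentially as
\(t\to\infty\), and
\begin{equation}\label{main-estimate}
        \left|\frac{\partial u}{\partial x}-1\right|<\frac12
        \qquad\text{whenever }t\ge\sqrt{2/3}.
\end{equation}
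Consequently, \(\dd u\) defines a nowhere vanishing harmonic one-form on
\(N_8\).
\end{theorem}

The half-space in \eqref{main-estimate} projects onto all of \(N_8\). The
estimate is possible because the meridian of the cusp is short. Every Fourier
mode of \(u-x\) that depends on \(x\) has frequency at least \(2\pi\), and such
a mode is already very small at height \(\sqrt{2/3}\). The slowly decaying modes
are not small there, but they depend only on \(y\) and \(t\), so they disappear
from \(\partial u/\partial x\).

To bound the Fourier coefficients we construct \(\dd u\) as an Eisenstein
series. This way of producing harmonic forms goes back to Harder \cite{Harder}.
Explicit harmonic functions of the same kind for Bianchi groups appear in the
work of Sczech \cite{Sczech} and Ito \cite{Ito}. What makes the present case
easy to compute is that \(\Gamma\) preserves a quadratic form over the field
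\(\OO/2\OO\) of four elements.

\subsection{Closing the cusps}

The passage to closed manifolds is a general statement about Dehn filling. We
need one definition.

\begin{definition}
Let \(N\) be a complete oriented hyperbolic three-manifold of finite volume. In
each cusp, choose coordinates in which the cusp is the quotient of
\(\{t\ge1\}\) by a lattice \(\Lambda\subset\C\). A harmonic one-form \(\alpha\)
on \(N\) is \emph{linear at the cusps} if in each cusp
\begin{equation}\label{linear-cusp}
        \alpha=\dd\bigl(\re(bz)+v\bigr),
        \qquad b\in\C\setminus\{0\},
\end{equation}
where \(v\) is \(\Lambda\)-periodic and decays exponentially in \(t\) together
with its derivatives.
\end{definition}

\begin{theorem}
\label{thm-filling}
Let \(\alpha\) be a nowhere vanishing harmonic one-form on \(N\) which is linear
at the cusps. Let \(M_j\) be closed manifolds or orbifolds obtained from \(N\)
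by Dehn filling, with filling coefficients tending to infinity at every cusp.
Suppose that the restrictions to \(N\) of classes \(\phi_j\in H^1(M_j;\R)\)
converge to \([\alpha]\). Then, for large \(j\), the harmonic representative of
\(\phi_j\) in the hyperbolic metric of \(M_j\) has no zeros.
\end{theorem}

The proof has two steps. We first show that the harmonic representatives
converge to \(\alpha\) on compact subsets of \(N\). For this we use the
hypercircle inequality of Prager and Synge \cite{PragerSynge}, which needs no
spectral gap. This convergence says nothing about the filling tubes, whose radii
tend to infinity. There we evaluate the form on a Killing field of the tube. The
result is a harmonic function which is positive on the boundary torus, so the
minimum principle excludes zeros inside.

\subsection{A four-dimensional consequence}

An oriented Riemannian four-manifold is \emph{almost-K\"ahler} if it has a
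closed self-dual two-form of constant length \(\sqrt2\). Bor,
Hern\'andez-Lamoneda and Salvai \cite{BHS} observed that they knew no compact
conformally flat almost-K\"ahler manifold which is not K\"ahler. Such metrics do
arise by deforming scalar-flat K\"ahler metrics on ruled surfaces; see Kim
\cite{Kim} and Bishop and LeBrun \cite{BishopLeBrun}. Those examples live on
K\"ahler surfaces by construction. Theorem~\ref{thm-main} gives examples of a
different topological type.

\begin{corollary}
\label{cor-almost-kahler}
Let \(M\) be any of the manifolds in Theorem~\ref{thm-main}. Then the aspherical
four-manifold \(M\times S^1\) has a locally conformally flat metric which is
almost-K\"ahler for both orientations. It is not homotopy equivalent to a
compact complex surface.
\end{corollary}

Section~\ref{sec-prelim} records the facts we use about the figure-eight group,
Dehn filling and harmonic forms. Section~\ref{sec-eisenstein} computes the
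Eisenstein series, and Section~\ref{sec-cusped} deduces
Theorem~\ref{thm-cusped}. Theorem~\ref{thm-filling} is proved in
Section~\ref{sec-filling}. Section~\ref{sec-closed} proves
Theorem~\ref{thm-main} and its corollary, and notes the limits of the method.

\section{The figure-eight group and Dehn filling}
\label{sec-prelim}

\subsection{The figure-eight group}

We use the following standard facts; see \cite{Riley,MaclachlanReid}. The group
\(\Gamma\) is torsion-free and has index \(12\) in \(\PSL(\OO)\). The manifold
\(N_8\) has one cusp, and it fibers over the circle with fiber a once-punctured
torus. The stabilizer of \(\infty\) consists of the translations by
\(\Z+2\sqrt3\,i\,\Z\). Translation by \(1\) is a meridian and generates
\(H_1(N_8;\Z)\). Translation by \(2\sqrt3\,i\) is the longitude; it bounds the
fiber, so it is null-homologous.

Put \(t_0=\sqrt{2/3}\).

\begin{lemma}
\label{lem-height}
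Every \(\Gamma\)-orbit in \(\HH\) meets \(\{t\ge t_0\}\).
\end{lemma}

\begin{proof}
In a given \(\PSL(\OO)\)-orbit, choose a point \((z,t)\) of maximal height. For
each \(d\in\OO\), the orbit contains a point of height \(t/(|z+d|^2+t^2)\), so
\(|z+d|^2+t^2\ge1\). The covering radius of \(\OO\) is \(1/\sqrt3\). Hence,
\(t^2\ge2/3\).

Since \(N_8\) has one cusp, every element of \(\PSL(\OO)\) has the form
\(p\gamma\), with \(\gamma\in\Gamma\) and \(p\in\PSL(\OO)\) fixing \(\infty\).
Such a \(p\) preserves \(t\). Thus, a point has the same maximal height under
the two groups.
\end{proof}

\subsection{Hyperbolic Dehn filling}

Let \(N=G\backslash\HH\) have finite volume, and let \(N_T\) be the compact
manifold obtained by removing \(\{t>T\}\) from each cusp. A filling coefficient
at a cusp is a nonzero element \(s\) of its lattice \(\Lambda\). If \(s\) is
\(k\) times a primitive element, we attach a solid torus whose meridian is that
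primitive element and whose core has cone angle \(2\pi/k\).

We use Thurston's Dehn filling theorem in the following form; see
\cite{Thurston}, and \cite{DunbarMeyerhoff} and \cite[Appendix B]{BoileauPorti}
for orbifolds. Suppose that the coefficients of \(M_j\) tend to infinity at
every cusp. Then \(M_j\) is hyperbolic for large \(j\), its volume tends to that
of \(N\), and the following hold.
\begin{enumerate}[label=(D\arabic*)]
\item The holonomy representations \(\rho_j:G\to\PSL(\C)\) can be chosen to
converge to the inclusion.
\item There are \(T_j\to\infty\) and embeddings \(N_{T_j}\to M_j\) in the
isotopy class given by the filling. Their lifts to \(\HH\) are
\(\rho_j\)-equivariant and converge to the identity in
\(C^\infty_{\mathrm{loc}}\).
\item The cores of the added solid tori are closed geodesics, with positive
lengths tending to zero.
\end{enumerate}
We use (D2) to regard \(N_T\) as a subset of \(M_j\). Its complement consists of
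one solid torus for each cusp, with orbifold fundamental group
\(\rho_j(\Lambda)\). Therefore, any form or vector field on \(\HH\) which is
invariant under \(\rho_j(\Lambda)\) descends to that solid torus.

\subsection{Two facts about harmonic forms}

Both of the next lemmas apply to closed oriented Riemannian three-orbifolds as
well as to manifolds. The first is the hypercircle inequality
\cite{PragerSynge}.

\begin{lemma}
\label{lem-hypercircle}
Let \(\beta\) be a closed one-form, \(\alpha\) the harmonic representative of
its class, and \(\sigma\) any closed two-form. Then
\[
        \|\beta-\alpha\|_{L^2}\le\|\beta-{*\sigma}\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The form \(\beta-\alpha\) is exact and \(\alpha-{*\sigma}\) is coclosed. They
are therefore orthogonal, and their sum is \(\beta-{*\sigma}\).
\end{proof}

\begin{lemma}
\label{lem-killing}
Let \(V\) be a compact connected domain with nonempty boundary. Let \(\alpha\)
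be a harmonic one-form and \(X\) a Killing field on \(V\). If \(\alpha(X)>0\) on
\(\partial V\), then \(\alpha(X)>0\) on \(V\).
\end{lemma}

\begin{proof}
In a local chart, \(\alpha=\dd h\) with \(h\) harmonic. Since \(X\) commutes
with the Laplacian, \(\alpha(X)=Xh\) is harmonic. The minimum principle gives
the conclusion.
\end{proof}

\section{The Eisenstein series}
\label{sec-eisenstein}

\subsection{A quadratic form modulo two}

Call an element of \(\OO\) \emph{even} if it lies in \(2\OO\), and \emph{odd}
otherwise. All congruences below are modulo \(2\OO\). Let \(\psi(d)\) be the
unique element of \(\{0,1,\omega,\omega^2\}\) congruent to \(d\). The function
\(\psi\) is multiplicative, and \(\psi(\varepsilon)^2=\varepsilon^2\) for each
of the six units \(\varepsilon\). For a row vector \(w=(c,d)\in\OO^2\), put
\[
        \chi(w)=\psi(d^2+cd+\omega^2c^2).
\]
We have \(wA=(c,c+d)\) and \(wB=(c-\omega d,d)\). These substitutions change the
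quadratic form by \(2cd+2c^2\) and by \(-2cd\), respectively. Hence,
\begin{equation}\label{chi-invariant}
        \chi(w\gamma)=\chi(w),
        \qquad \gamma\in\Gamma.
\end{equation}

For \(\mu\in\OO\), define
\[
        e_\mu(z)=\exp\bigl(i\kappa\im(\mu z)\bigr),
        \qquad
        \kappa=\frac{2\pi}{\sqrt3}.
\]
If \(n,r\in\OO\), then \(e_n(r)=1\) when \(nr\equiv0\) or \(1\), and
\(e_n(r)=-1\) otherwise. Set
\[
        S(c,n)=\sum_{r\in\OO/2\OO}\chi(c,r)\,e_n(r).
\]

\begin{lemma}
\label{lem-gauss}
If \(c\) is even, then \(S(c,n)=2\psi(n)\). If \(c\) is odd, then
\[
        S(c,n)=\psi(c)^2\cdot
        \begin{cases}
        -2, & cn\equiv0,\\
        -2\sqrt3\,i, & cn\equiv1,\\
        0, & cn\equiv\omega\text{ or }\omega^2.
        \end{cases}
\]
\end{lemma}

\begin{proof}
Let \(c\) be even, so that \(\chi(c,r)=\psi(r)^2\). If \(n\) is even, the sum is
\(1+\omega^2+\omega=0\). If \(n\) is odd, replacing \(r\) by \(r/n\) in
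\(\OO/2\OO\) gives \(\psi(n)^{-2}(1-\omega^2-\omega)=2\psi(n)\).

Let \(c\) be odd. Then \(\chi(c,cr)=\psi(c)^2\psi(r^2+r+\omega^2)\). The last
factor is \(\omega^2\) for \(r=0,1\), and it is \(\omega\) for
\(r=\omega,\omega^2\). Thus,
\[
        S(c,n)=\psi(c)^2\Bigl[\omega^2\bigl(1+e_{cn}(1)\bigr)
        +\omega\bigl(e_{cn}(\omega)+e_{cn}(\omega^2)\bigr)\Bigr].
\]
In the three cases, the bracket equals \(2\omega^2+2\omega\),
\(2\omega^2-2\omega\) and \(0\).
\end{proof}

\subsection{A special value}

For \(\re s>0\), let
\[
        Z(s)=\sum_{d\in\OO\setminus\{0\}}\frac{\psi(d)^2}{d^2|d|^{2s}}.
\]
This is \(6L(1+s)\), where \(L\) is the \(L\)-function of the nontrivial Hecke
character \((d)\mapsto\psi(d)^2\bar d/d\). By Hecke's theorem
\cite[Chapter VII]{Neukirch}, \(Z\) extends to an entire function.

\begin{lemma}
\label{lem-special-value}
We have \(|Z(0)|>33/8\).
\end{lemma}

\begin{proof}
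The summand is unchanged when \(d\) is multiplied by \(\omega\). Hence, for
\(s>0\),
\[
        Z(s)=3\sum_{d\equiv1}d^{-2}|d|^{-2s}
        =\frac3{4^{1+s}}\sum_{\lambda\in\OO}
        \bigl(\lambda+\tfrac12\bigr)^{-2}\bigl|\lambda+\tfrac12\bigr|^{-2s}.
\]
The sum \(\sum_{\lambda\ne0}\lambda^{-2}|\lambda|^{-2s}\) vanishes, by the
substitution \(\lambda\mapsto\omega\lambda\). Subtract it term by term. The
resulting terms are \(O(|\lambda|^{-3})\), uniformly for \(0<s\le1\). Letting
\(s\to0\) gives
\[
        Z(0)=\tfrac34\,\wp(\tfrac12),
\]
where \(\wp\) is the Weierstrass function of \(\OO\).

For this lattice \(g_2=0\), so
\(\wp(\frac12)^3=g_3/4=35\sum_{\lambda\ne0}\lambda^{-6}\). The six units
contribute \(6\) to the last sum. Moreover,
\[
        \sum_{\lambda\ne0}|\lambda|^{-6}
        =6\,\zeta(3)\bigl(1-2^{-3}+4^{-3}-5^{-3}+\cdots\bigr)
        <6\,\zeta(3)<7.22.
\]
Therefore, \(|\wp(\frac12)|^3>35(6-1.22)>5.5^3\), and the claim follows.
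\end{proof}

\subsection{The Fourier expansion}

Let \(K_\nu\) denote the modified Bessel function. Let \(\tau(\mu)\) be the
number of ideals of \(\OO\) which divide \(\mu\).

\begin{proposition}
\label{prop-expansion}
There is a harmonic function on \(\HH\) of the form
\begin{equation}\label{u-expansion}
        u(z,t)=x+\re\sum_{\mu\in\Z[\sqrt{-3}]\setminus\{0\}}
        a_\mu\,tK_1(\kappa|\mu|t)\,e_\mu(z)
\end{equation}
such that \(\dd u\) is \(\Gamma\)-invariant. Its coefficients satisfy
\begin{equation}\label{coefficient-bound}
        |a_\mu|\le4.6\,\tau(\mu),
        \qquad
        a_{\pm\sqrt{-3}}=0.
\end{equation}
\end{proposition}

\begin{proof}
We first define an invariant series. For \(w=(c,d)\in\C^2\setminus\{0\}\),
choose \(\gamma\in\SL(\C)\) with bottom row \(w\), and put
\(h_w=t\circ\gamma\) and \(\eta_w=\gamma^*\dd z\). Then
\[
        h_w=\frac{t}{|cz+d|^2+|c|^2t^2},
        \qquad
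        \eta_w=
        \begin{cases}
        d^{-2}\,\dd z, & c=0,\\[2pt]
        -c^{-2}\,\dd\Bigl(\dfrac{\overline{z+d/c}}{|z+d/c|^2+t^2}\Bigr),
        & c\ne0.
        \end{cases}
\]
These depend only on \(w\), and \(\gamma^*h_w=h_{w\gamma}\),
\(\gamma^*\eta_w=\eta_{w\gamma}\) for every \(\gamma\in\SL(\C)\). The hyperbolic
norm of \(\eta_w\) is \(\sqrt2\,h_w\), and \(1/h_w\) is a positive definite
quadratic form in \(w\in\R^4\). Hence,
\[
        E_s=\sum_{w\in\OO^2\setminus\{0\}}\chi(w)\,h_w^s\,\eta_w
\]
converges absolutely and locally uniformly for \(\re s>1\). By
\eqref{chi-invariant}, it is \(\Gamma\)-invariant.

The terms with \(c=0\) add up to \(Z(s)t^s\,\dd z\). For \(c\ne0\), we have
\(h_w^s\eta_w=c^{-2}|c|^{-2s}G_s(z+d/c,t)\), where
\[
        G_s(z,t)
        =-\Bigl(\frac{t}{|z|^2+t^2}\Bigr)^{s}
        \dd\Bigl(\frac{\bar z}{|z|^2+t^2}\Bigr)
        =-t^s\,
        \frac{t^2\,\dd\bar z-\bar z^2\,\dd z-2t\bar z\,\dd t}
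             {(|z|^2+t^2)^{s+2}}.
\]
Let \(\widehat G_s(\mu,t)=\int_\C G_s(z,t)\overline{e_\mu(z)}\,\dd x\,\dd y\),
the integral being taken coefficient by coefficient. Rotational symmetry removes
two of the three coefficients when \(\mu=0\), and
\begin{equation}\label{zero-mode}
        \widehat G_s(0,t)=-\frac{\pi t^{-s}}{s+1}\,\dd\bar z.
\end{equation}

For the other modes we use the classical formula
\begin{equation}\label{bessel-transform}
        \int_\C\frac{e^{-i\re(\bar\xi z)}}{(|z|^2+t^2)^{\nu+1}}\,\dd x\,\dd y
        =\frac{2\pi}{\nu!}\Bigl(\frac{|\xi|}{2t}\Bigr)^{\nu}K_\nu(|\xi|t),
        \qquad \xi\ne0,
\end{equation}
in which \(1/\nu!\) is the entire reciprocal of Euler's factorial function. The
character \(e_\mu\) corresponds to \(\bar\xi=-i\kappa\mu\). Each coefficient of
\(\widehat G_s(\mu,t)\) is a power of \(t\) times a derivative in \(\xi\), of
order at most two, of \eqref{bessel-transform} with \(\nu=s+1\). Thus, for
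\(\mu\ne0\), it is entire in \(s\). It decays exponentially in \(|\mu|\),
locally uniformly in \((s,t)\).

As \(s\to0\), \(G_s\) converges as a tempered distribution in \(z\) to the
exterior derivative of \(-\bar z/(|z|^2+t^2)\). By \eqref{bessel-transform} with
\(\nu=0\), understood distributionally, and \(K_0'=-K_1\), this function has
Fourier transform \(2\pi i(\bar\xi/|\xi|)tK_1(|\xi|t)\) away from \(\xi=0\).
Therefore,
\begin{equation}\label{nonzero-mode}
        \widehat G_0(\mu,t)\,e_\mu(z)
        =\dd\Bigl(2\pi\frac{\mu}{|\mu|}\,tK_1(\kappa|\mu|t)\,e_\mu(z)\Bigr).
\end{equation}

We now apply Poisson summation, for \(\re s>1\). The lattice \((2/c)\OO\) has
covolume \(2\sqrt3/|c|^2\), and the characters which are trivial on it are the
\(e_{cn}\), \(n\in\OO\). Splitting \(d\) into classes modulo \(2\OO\), we obtain
\[
        \sum_{d\in\OO}\chi(c,d)\,G_s(z+d/c,t)
        =\frac{|c|^2}{2\sqrt3}\sum_{n\in\OO}
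        S(c,n)\,\widehat G_s(cn,t)\,e_{cn}(z).
\]
By Lemma~\ref{lem-gauss}, \(S(c,0)=-2\psi(c)^2\) for every \(c\). Summing over
\(c\) and using \eqref{zero-mode} gives
\begin{equation}\label{E-expansion}
        E_s=Z(s)t^s\,\dd z
        +\frac{\pi Z(s-1)}{\sqrt3\,(s+1)}\,t^{-s}\,\dd\bar z
        +\frac1{2\sqrt3}\sum_{\mu\in\OO\setminus\{0\}}
        B_s(\mu)\,\widehat G_s(\mu,t)\,e_\mu(z),
\end{equation}
where
\[
        B_s(\mu)=\sum_{\substack{c,n\in\OO\\ cn=\mu}}
        \frac{\bar c}{c}\,|c|^{-2s}S(c,n).
\]
The right side of \eqref{E-expansion} is holomorphic for \(\re s>-1\). By
analytic continuation, it is \(\Gamma\)-invariant throughout this half-plane.

At \(s=0\), formula \eqref{nonzero-mode} shows that \(E_0=\dd U\), with
\[
        U=Z(0)\,z+\frac{\pi}{\sqrt3}Z(-1)\,\bar z
        +\frac{\pi}{\sqrt3}\sum_{\mu\ne0}
        \frac{\mu}{|\mu|}B_0(\mu)\,tK_1(\kappa|\mu|t)\,e_\mu(z).
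\]
Each term is annihilated by the hyperbolic Laplacian
\(t^2(\partial_x^2+\partial_y^2+\partial_t^2)-t\partial_t\). Hence, \(U\) is
harmonic. The closed form \(E_0\) descends to \(N_8\), so its period along the
null-homologous longitude is zero. All the \(e_\mu\) have period \(2\sqrt3\,i\).
It follows that the coefficients of \(z\) and \(\bar z\) in \(U\) are equal.

Put \(u=\re\bigl(U/(2Z(0))\bigr)\). This has the form \eqref{u-expansion}, with
\[
        a_\mu=\frac{\pi}{2\sqrt3\,Z(0)}\,\frac{\mu}{|\mu|}\,B_0(\mu),
\]
except that the sum is so far over \(\OO\setminus\{0\}\). If
\(\mu\equiv\omega\) or \(\omega^2\), every divisor of \(\mu\) is odd, and
\(B_0(\mu)=0\) by Lemma~\ref{lem-gauss}. The remaining classes \(0\) and \(1\)
make up \(\Z[\sqrt{-3}]\).

The sum defining \(B_0(\mu)\) has \(6\tau(\mu)\) terms, each of modulus at most
\(2\sqrt3\). By Lemma~\ref{lem-special-value},
\[
        |a_\mu|\le\frac{6\pi}{|Z(0)|}\,\tau(\mu)\le4.6\,\tau(\mu).
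\]
Finally, let \(\mu=\pm\sqrt{-3}\), so that \(\mu\equiv1\). Then
\(B_0(\mu)=-2\sqrt3\,i\sum_{c\mid\mu}(\bar c/c)\psi(c)^2\). The summand is \(1\)
for the six units and \(-1\) for the six associates of \(\sqrt{-3}\). Thus,
\(B_0(\mu)=0\).
\end{proof}

\section{Nonvanishing on the figure-eight knot complement}
\label{sec-cusped}

\begin{proof}[Proof of Theorem~\ref{thm-cusped}]
Let \(u\) be the function of Proposition~\ref{prop-expansion}. The exponential
decay of \(u-x\) and its derivatives follows from \eqref{u-expansion} and
\eqref{coefficient-bound}. Write \(\mu=k+m\sqrt{-3}\), with \(k,m\in\Z\). Then
\[
        |\mu|^2=k^2+3m^2,
        \qquad
        e_\mu(z)=\exp\bigl(2\pi i(mx+ky/\sqrt3)\bigr).
\]
Only the terms with \(m\ne0\) contribute to \(\partial(u-x)/\partial x\).

The function \(X\mapsto XK_1(X)\) is decreasing. Also,
\[
        K_1(X)=\sqrt{\frac{2}{X}}\,e^{-X}
        \int_0^\infty e^{-r}\sqrt r\,\Bigl(1+\frac r{2X}\Bigr)^{1/2}\dd r
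        \le\sqrt{\frac{\pi}{2X}}\,e^{-X}\Bigl(1+\frac3{8X}\Bigr).
\]
We have \(\kappa t_0=2\pi\sqrt2/3>2.96\), and \(\kappa|\mu|t_0>5\) when
\(m\ne0\). Consequently, for \(t\ge t_0\) and \(m\ne0\),
\[
        tK_1(\kappa|\mu|t)\le t_0K_1(\kappa|\mu|t_0)
        \le0.64\,|\mu|^{-1/2}e^{-2.96|\mu|}.
\]
Since \(2\pi\cdot4.6\cdot0.64<19\), \eqref{coefficient-bound} gives
\begin{equation}\label{derivative-sum}
        \left|\frac{\partial u}{\partial x}-1\right|
        \le19\sum_{m\ne0,\ |\mu|^2>3}|m|\,\tau(\mu)\,|\mu|^{-1/2}e^{-2.96|\mu|}.
\end{equation}

The values of \(|\mu|^2\) below \(12\) in this sum are \(4\) and \(7\). Each is
taken by four elements \(\mu\), all with \(|m|=1\) and \(\tau(\mu)=2\). Their
contributions to \eqref{derivative-sum} are
\[
        152\cdot4^{-1/4}e^{-5.92}<0.29
        \qquad\text{and}\qquad
        152\cdot7^{-1/4}e^{-2.96\sqrt7}<0.04.
\]

It remains to bound the tail. For a prime ideal of norm \(q\) and an exponent
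\(l\ge1\), we have \(l+1\le q^{l/2}\) unless \(q=3\) and \(l=1\). Hence,
\(\tau(\mu)\le2|\mu|/\sqrt3\). Also, \(|m|\le|\mu|/\sqrt3\), and at most
\(4\sqrt{\nu/3}\) elements with \(m\ne0\) satisfy \(|\mu|^2=\nu\). The tail is
therefore at most
\[
        19\cdot\frac23\cdot\frac4{\sqrt3}
        \sum_{\nu\ge12}\nu^{5/4}e^{-2.96\sqrt\nu}
        <30\sum_{\nu\ge12}\nu^{5/4}e^{-2.96\sqrt\nu}.
\]
The summand is decreasing. Put \(r_0=\sqrt{12}\), and use
\(r^{7/2}\le r_0^{7/2}e^{3.5(r-r_0)/r_0}\) to get
\[
\begin{aligned}
        \sum_{\nu\ge12}\nu^{5/4}e^{-2.96\sqrt\nu}
        &\le r_0^{5/2}e^{-2.96r_0}+2\int_{r_0}^\infty r^{7/2}e^{-2.96r}\,\dd r\\
        &\le\Bigl(r_0^{5/2}+\frac{2r_0^{7/2}}{2.96-3.5/r_0}\Bigr)e^{-2.96r_0}
        <0.0036.
\end{aligned}
\]
Thus, the tail is less than \(0.11\). The right side of \eqref{derivative-sum}
is less than \(0.29+0.04+0.11<1/2\), which proves \eqref{main-estimate}.

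By Lemma~\ref{lem-height}, each point of \(N_8\) has a lift with \(t\ge t_0\).
At that lift \(\partial u/\partial x>1/2\), so \(\dd u\ne0\).
\end{proof}

\section{Nonvanishing after Dehn filling}
\label{sec-filling}

Throughout this section, \(N\), \(\alpha\), \(M_j\) and \(\phi_j\) are as in
Theorem~\ref{thm-filling}. We write \(\alpha_j\) for the harmonic representative
of \(\phi_j\). The Hodge operators of \(N\) and \(M_j\) are \(*\) and \(*_j\).

\subsection{A model in the tube}

\begin{lemma}
\label{lem-tube}
Fix a cusp with lattice \(\Lambda\), and let \(b\) be as in
\eqref{linear-cusp}. For large \(j\), there are a harmonic function \(H_j\) and
a Killing field \(X_j\) on \(\HH\) with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \(H_j\circ\rho_j(\lambda)=H_j+\phi_j(\lambda)\) for \(\lambda\in\Lambda\),
and \(X_j\) is invariant under \(\rho_j(\Lambda)\).
\item In \(C^\infty_{\mathrm{loc}}(\HH)\), the function \(H_j\) converges to
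\(\re(bz)\), and \(X_j\) converges to the constant horizontal field \(X\) with
value \(\bar b\).
\end{enumerate}
\end{lemma}

\begin{proof}
By (D3), the group \(\rho_j(\Lambda)\) fixes the two endpoints of a geodesic. By
(D1), both endpoints converge to \(\infty\). After conjugating by isometries
which tend to the identity, we may assume that the endpoints are \(\infty\) and
\(p_j\in\C\), with \(p_j\to\infty\). Then
\[
        \rho_j(\lambda):z\longmapsto p_j+e^{\ell_j(\lambda)}(z-p_j),
\]
where the homomorphisms \(\ell_j:\Lambda\to\C\) can be chosen to tend to zero.
Since \(\rho_j(\lambda)\) converges to translation by \(\lambda\), we have
\begin{equation}\label{translation-limit}
        -p_j\ell_j(\lambda)\longrightarrow\lambda.
\end{equation}

The real homomorphisms \(\re\ell_j\) and \(\phi_j|_\Lambda\) both vanish on the
filling coefficient. The first is nonzero, by (D3). As \(\Lambda\) has rank two,
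\(\phi_j|_\Lambda=c_j\re\ell_j\) for some \(c_j\in\R\). Put \(b_j=-c_j/p_j\).
Then
\[
        \re\bigl(b_j\cdot(-p_j\ell_j(\lambda))\bigr)=\phi_j(\lambda)
        \longrightarrow\re(b\lambda).
\]
Applying this and \eqref{translation-limit} to a basis of \(\Lambda\) gives
\(b_j\to b\).

Define
\[
        H_j(z,t)=\frac{c_j}2\log\frac{|z-p_j|^2+t^2}{|p_j|^2}.
\]
A direct calculation shows that \(H_j\) is harmonic. It increases by
\(c_j\re\ell_j(\lambda)=\phi_j(\lambda)\) under \(\rho_j(\lambda)\). On compact
sets,
\[
        H_j=\re(b_jz)+O(|c_j|/|p_j|^2)=\re(b_jz)+O(1/|p_j|),
\]
and the same holds for derivatives.

Let \(X_j\) generate the one-parameter group of isometries
\(z\mapsto p_j+e^{-r\bar b/p_j}(z-p_j)\), \(r\in\R\). This group commutes with
\(\rho_j(\Lambda)\). The field \(X_j\) has horizontal component
\(\bar b(1-z/p_j)\) and vertical component \(-t\re(\bar b/p_j)\). Hence, it
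converges to \(X\).
\end{proof}

\subsection{Convergence of the harmonic forms}

\begin{proposition}
\label{prop-convergence}
The forms \(\alpha_j\) converge to \(\alpha\) in \(C^\infty_{\mathrm{loc}}(N)\).
\end{proposition}

\begin{proof}
Fix a large \(T\). We construct a closed one-form \(\beta_j\) and a closed
two-form \(\sigma_j\) on \(M_j\), and apply Lemma~\ref{lem-hypercircle}. The
construction is the same at every cusp, so we describe it at one. Let
\(C=\{T\le t\le T+1\}\) be the collar. Let \(\varrho\) be a fixed cutoff
function of \(t-T\), equal to \(1\) near \(t=T\) and to \(0\) near \(t=T+1\). By
Lemma~\ref{lem-tube}, \(\dd H_j\) descends to the solid torus bounded by
\(\{t=T\}\). On \(C\), it converges smoothly to \(\dd\re(bz)\).

Since \(H^1(N_{T+1};\R)\) is finite-dimensional, there are closed forms
\(\theta_j\to0\) in \(C^\infty(N_{T+1})\) such that \(\alpha+\theta_j\)
represents the restriction of \(\phi_j\). On \(C\), the closed form
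\(\alpha+\theta_j-\dd H_j\) has no periods and converges to \(\dd v\). Hence, it
equals \(\dd f_j\), with \(f_j\to v\) smoothly. Put
\[
        \beta_j=
        \begin{cases}
        \alpha+\theta_j & \text{on }N_T,\\
        \dd H_j+\dd(\varrho f_j) & \text{on }C,\\
        \dd H_j & \text{on the rest of the solid torus}.
        \end{cases}
\]
This form is smooth and closed. It represents \(\phi_j\), because restriction
from \(H^1(M_j;\R)\) to \(H^1(N_T;\R)\) is injective.

We next construct \(\sigma_j\). In the cusp, \(*\dd v\) is closed and decays
exponentially. Therefore, \(*\dd v=\dd\vartheta\), where
\[
        \vartheta=-\int_t^\infty\iota_{\partial_t}(*\dd v)\,\dd t
\]
also decays exponentially, with its derivatives. The form \(*\dd\re(bz)\)
vanishes on the tori \(\{t=\mathrm{const}\}\). Hence, \(*\alpha\) has integral
zero over these tori. So does \(*_j\dd H_j\), since it is closed on the solid
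torus. Thus,
\[
        {*\alpha}-{*_j\dd H_j}-\dd\vartheta
\]
is exact on \(C\), and it tends smoothly to zero. It has primitives which tend
smoothly to zero on this fixed compact collar. Consequently,
\({*\alpha}-{*_j\dd H_j}=\dd\vartheta_j\), with \(\vartheta_j\to\vartheta\). Put
\[
        \sigma_j=
        \begin{cases}
        {*\alpha} & \text{on }N_T,\\
        {*_j\dd H_j}+\dd(\varrho\vartheta_j) & \text{on }C,\\
        {*_j\dd H_j} & \text{on the rest of the solid torus}.
        \end{cases}
\]
This form is also smooth and closed.

The difference \(\beta_j-{*_j\sigma_j}\) vanishes outside \(N_{T+1}\), and it
tends to zero on \(N_T\). On each collar, it tends to
\(\dd(\varrho v)-{*\dd(\varrho\vartheta)}\). Let \(\varepsilon(T)\) be the
\(L^2\) norm of this limit over the union of the collars. Exponential decay
gives \(\varepsilon(T)\to0\) as \(T\to\infty\). By Lemma~\ref{lem-hypercircle},
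\[
        \limsup_{j\to\infty}\|\alpha_j-\alpha\|_{L^2(N_T)}\le\varepsilon(T).
\]
Letting \(T\to\infty\) proves convergence in \(L^2_{\mathrm{loc}}(N)\). The
forms \(\alpha_j\) are harmonic for metrics which converge smoothly on compact
sets. Interior elliptic estimates therefore give convergence in
\(C^\infty_{\mathrm{loc}}(N)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-filling}]
In each cusp, \(\alpha(X)=|b|^2+Xv\). Choose \(T\) so large that
\(\alpha(X)>0\) on every component of \(\partial N_T\). By
Proposition~\ref{prop-convergence} and Lemma~\ref{lem-tube}, for large \(j\) the
form \(\alpha_j\) has no zeros on \(N_T\), and \(\alpha_j(X_j)>0\) on
\(\partial N_T\). On each complementary solid torus, \(X_j\) is a well-defined
Killing field. Lemma~\ref{lem-killing} gives \(\alpha_j(X_j)>0\) there. Hence,
\(\alpha_j\) has no zeros on \(M_j\).
\end{proof}

\section{The closed examples and their consequences}
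\label{sec-closed}

\subsection{Harmonic fibrations}

Let \(\alpha=\dd u\) be the form of Theorem~\ref{thm-cusped}. It is linear at
the cusp, with \(b=1\). Its class generates \(H^1(N_8;\Z)\).

A nowhere vanishing harmonic one-form with integer periods on a closed manifold
is the differential of a harmonic submersion to \(\R/\Z\). Such a submersion is
a fibration, by Ehresmann's theorem.

\begin{proof}[Proof of Theorem~\ref{thm-main}(i)]
Let \(Q_k\) be the orbifold obtained by filling \(N_8\) along \(k\) times the
longitude. The class \([\alpha]\) vanishes on the longitude, so it extends to
\(Q_k\). By Theorem~\ref{thm-filling}, for every sufficiently large \(k\) the
orbifold \(Q_k\) is hyperbolic and the harmonic representative \(\alpha_k\) of
this class has no zeros.

Take \(k=2g-1\). Let \(F\) be the fiber of \(N_8\), regarded as a compact torus
with one boundary component, and let \(f\) be the monodromy. Let two free
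generators of \(\pi_1F\) act on \(\Z/k\) by \(r\mapsto r+1\) and \(r\mapsto-r\).
Their commutator is translation by \(\pm2\), which is a \(k\)-cycle since \(k\)
is odd. The corresponding \(k\)-sheeted cover \(\widehat F\to F\) is connected
and has one boundary component. Its Euler characteristic is \(-k\), so its genus
is \(g\).

The group \(\pi_1F\) has only finitely many subgroups of index \(k\). Hence,
some power \(f^l\), \(l\ge1\), lifts to \(\widehat F\). The mapping torus of the
lift is a finite cover of the knot exterior, and \(\partial\widehat F\) covers
the longitude \(k\) times. Fill this mapping torus along \(\partial\widehat F\).
We obtain a closed oriented manifold \(M_g\), which is a bundle over the circle
with fibers of genus \(g\). The covering extends over the solid tori to an
orbifold covering \(M_g\to Q_k\). In particular, \(M_g\) is hyperbolic.

The pullback of \(\alpha_k/l\) is harmonic, has no zeros, and represents the
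primitive integral class of this bundle. It is therefore the differential of a
harmonic fibration with connected fibers. Their fundamental group is the kernel
of the class, so they have genus \(g\).

Finally, the orbifold group of \(Q_k\) contains a rotation through the angle
\(2\pi/k\). Its invariant trace field thus contains \(\cos(2\pi/k)\), and the
degrees of these fields tend to infinity. The invariant trace field is a number
field which depends only on the commensurability class
\cite[Chapter 3]{MaclachlanReid}. Hence, infinitely many classes occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(ii)]
Let \(G\) be the intersection of the conjugates of \(\Gamma\) in \(\PSL(\OO)\),
and put \(N=G\backslash\HH\). This is a finite cover of \(N_8\). The pullback of
\(\alpha\), again denoted by \(\alpha\), has no zeros and is linear at the
cusps.

The group \(\PSL(\OO)\) acts on \(N\) by isometries, and it is transitive on the
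cusps. It contains the rotation \(R(z,t)=(\omega z,t)\). At the cusp \(\infty\),
the forms \(\alpha\) and \(R^*\alpha\) have linear parts \(\dd\re z\) and
\(\dd\re(\omega z)\), which are independent. It follows that the restriction map
\[
        H^1(N;\R)\longrightarrow\operatorname{Hom}(\Lambda,\R)
\]
is onto for the lattice \(\Lambda\) of that cusp, and hence for every cusp.

For each cusp, the classes whose restriction is proportional to that of
\([\alpha]\) therefore form a proper subspace of \(H^1(N;\R)\). Choose rational
classes \(\phi_j\to[\alpha]\) outside these finitely many subspaces. At each
cusp, the kernel of \(\phi_j\) is generated by a primitive element \(s_j\). The
lines \(\R s_j\) converge to the kernel of \([\alpha]\) and are different from
it. Thus, \(|s_j|\to\infty\).

Fill each cusp along its element \(s_j\). This gives closed manifolds \(M_j\) to
which the classes \(\phi_j\) extend. For large \(j\), they are hyperbolic, and
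Theorem~\ref{thm-filling} shows that the harmonic representative of \(\phi_j\)
has no zeros. A positive multiple of it has integer periods and defines a
harmonic fibration. The volumes of the \(M_j\) converge to that of \(N\). By
(D3), their systoles tend to zero, so infinitely many of them are distinct.
\end{proof}

\subsection{Conformally flat almost-K\"ahler metrics}

\begin{proof}[Proof of Corollary~\ref{cor-almost-kahler}]
Let \(h\) be the hyperbolic metric of \(M\), and let \(\alpha\) be a nowhere
vanishing harmonic one-form. The product metric \(h+\dd\theta^2\) on
\(M\times S^1\) is locally conformally flat. Indeed, in upper half-space
coordinates,
\[
        t^2(h+\dd\theta^2)=\dd x^2+\dd y^2+\dd t^2+t^2\dd\theta^2
\]
is a Euclidean metric in cylindrical coordinates. Consider the forms
\[
        \Omega_\pm=\dd\theta\wedge\alpha\pm{*\alpha},
\]
which are those of Thurston's symplectic construction \cite{Thurston76}. They
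are closed, and they have length \(\sqrt2\,|\alpha|\) in the product metric. One
is self-dual and the other is anti-self-dual. These two conditions are
conformally invariant, and in the smooth metric
\[
        |\alpha|\,(h+\dd\theta^2)
\]
both forms have length \(\sqrt2\). This proves the first assertion.

Suppose that a compact complex surface \(Y\) is homotopy equivalent to
\(M\times S^1\). Then \(Y\) is aspherical, has Euler number zero, and has
\(b_1(Y)\ge2\). We use the Enriques--Kodaira classification \cite{BHPV}.
Asphericity implies that \(Y\) is minimal and is not rational, ruled, K3 or
Enriques. It is not of class VII, where \(b_1=1\), nor of general type, where
the Euler number is positive. Thus, \(Y\) is a torus, or an elliptic surface
whose only singular fibers are multiples of smooth curves.

In either case, \(\pi_1Y\) has a normal abelian subgroup whose quotient is
trivial or a two-dimensional orbifold group. A normal abelian subgroup of
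\(\pi_1M\times\Z\) lies in the factor \(\Z\), because \(\pi_1M\) has no
nontrivial normal abelian subgroup. Hence, the quotient contains \(\pi_1M\).
This is impossible: \(\pi_1M\) has cohomological dimension three, whereas a
two-dimensional orbifold group has virtual cohomological dimension at most two.
\end{proof}

\begin{remark}
The cusped estimate \eqref{main-estimate} is explicit, but the proof of
Proposition~\ref{prop-convergence} gives no rate of convergence. We have
therefore not computed the threshold for \(g\) in Theorem~\ref{thm-main}, and we
make no claim about small genus. The argument also does not decide whether every
closed hyperbolic three-manifold has a finite cover with a harmonic fibration.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Agol}
I. Agol, The virtual Haken conjecture,
\emph{Doc. Math.} \textbf{18} (2013), 1045--1087.

\bibitem{BHPV}
W. Barth, K. Hulek, C. Peters and A. Van de Ven,
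\emph{Compact Complex Surfaces}, 2nd ed., Springer-Verlag, Berlin, 2004.

\bibitem{BishopLeBrun}
C. J. Bishop and C. LeBrun,
Anti-self-dual \(4\)-manifolds, quasi-Fuchsian groups, and almost-K\"ahler
geometry, arXiv:1708.03824.

\bibitem{BoileauPorti}
M. Boileau and J. Porti,
\emph{Geometrization of \(3\)-Orbifolds of Cyclic Type},
Ast\'erisque, vol. 272, Soc. Math. France, 2001.

\bibitem{BHS}
G. Bor, L. Hern\'andez-Lamoneda and M. Salvai,
Orthogonal almost-complex structures of minimal energy, arXiv:math/0609511.

\bibitem{BrockDunfield}
J. F. Brock and N. M. Dunfield,
Norms on the cohomology of hyperbolic \(3\)-manifolds,
\emph{Invent. Math.} \textbf{210} (2017), 531--558.

\bibitem{Calabi}
E. Calabi, An intrinsic characterization of harmonic one-forms,
in \emph{Global Analysis (Papers in Honor of K. Kodaira)},
Univ. Tokyo Press, Tokyo, 1969, 101--117.

\bibitem{CDDP}
M. Ceki\'c, B. Delarue, S. Dyatlov and G. P. Paternain,
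The Ruelle zeta function at zero for nearly hyperbolic \(3\)-manifolds,
arXiv:2009.08558.

\bibitem{DunbarMeyerhoff}
W. D. Dunbar and G. R. Meyerhoff, Volumes of hyperbolic \(3\)-orbifolds,
\emph{Indiana Univ. Math. J.} \textbf{43} (1994), 611--637.

\bibitem{Han}
X. H. Han,
Harmonic forms, minimal surfaces and norms on cohomology of hyperbolic
\(3\)-manifolds, arXiv:2011.14457.

\bibitem{Harder}
G. Harder, On the cohomology of \(SL(2,\mathcal O)\),
in \emph{Lie Groups and Their Representations}, Halsted, New York, 1975,
139--150.

\bibitem{Hass}
J. Hass, Minimal fibrations of hyperbolic \(3\)-manifolds, arXiv:1512.04145.

\bibitem{HuangWang}
Z. Huang and B. Wang,
Complex length of short curves and minimal fibration in hyperbolic
\(3\)-manifolds fibering over the circle, arXiv:1512.03858.

\bibitem{Ito}
H. Ito,
A function on the upper half space which is analogous to the imaginary part of
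\(\log\eta(z)\),
\emph{J. Reine Angew. Math.} \textbf{373} (1987), 148--165.

\bibitem{Kim}
I. Kim, Almost-K\"ahler anti-self-dual metrics, arXiv:1511.07656.

\bibitem{MaclachlanReid}
C. Maclachlan and A. W. Reid,
\emph{The Arithmetic of Hyperbolic \(3\)-Manifolds},
Graduate Texts in Mathematics, vol. 219, Springer-Verlag, New York, 2003.

\bibitem{Neukirch}
J. Neukirch, \emph{Algebraic Number Theory}, Springer-Verlag, Berlin, 1999.

\bibitem{PragerSynge}
W. Prager and J. L. Synge,
Approximations in elasticity based on the concept of function space,
\emph{Quart. Appl. Math.} \textbf{5} (1947), 241--269.

\bibitem{Riley}
R. Riley, A quadratic parabolic group,
\emph{Math. Proc. Cambridge Philos. Soc.} \textbf{77} (1975), 281--288.

\bibitem{Sczech}
R. Sczech, Dedekindsummen mit elliptischen Funktionen,
\emph{Invent. Math.} \textbf{76} (1984), 523--551.

\bibitem{Stern}
D. Stern, Scalar curvature and harmonic maps to \(S^1\),
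\emph{J. Differential Geom.} \textbf{122} (2022), 259--269.

\bibitem{Thurston76}
W. P. Thurston, Some simple examples of symplectic manifolds,
\emph{Proc. Amer. Math. Soc.} \textbf{55} (1976), 467--468.

\bibitem{Thurston}
W. P. Thurston, \emph{The Geometry and Topology of Three-Manifolds},
lecture notes, Princeton University, 1978--1980.

\bibitem{Tischler}
D. Tischler, On fibering certain foliated manifolds over \(S^1\),
\emph{Topology} \textbf{9} (1970), 153--154.

\end{thebibliography}
\end{document}
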